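\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[final]{hyperref}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Interpolation and sampling in general Bergman spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the Carleson measures and the interpolating and sampling sequences for every $L^p$ space of analytic functions on the unit disk, $1<p<\infty$, in which division by Blaschke factors is uniformly bounded. The underlying measure is otherwise arbitrary; it need not be radial or come from a subharmonic weight. A single inequality over dyadic sawtooth regions contains both Carleson's condition for Hardy spaces and the density condition for Bergman spaces. The hypothesis on division holds precisely when all interpolating sequences are separated.
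\end{abstract}
\maketitle

\section{Introduction}

The two basic interpolation theorems on the unit disk $\D$ look quite different. Carleson's condition for the Hardy spaces \cite{Ca,SS} asks for a bound whose size is immaterial, while Seip's condition for the standard Bergman spaces \cite{Se0} is a strict density inequality. Density theorems were later proved for weights $e^{-\phi}$ with $\Delta\phi$ comparable to $(1-|z|^2)^{-2}$ \cite{BO,Se,OS}, for rapidly decreasing radial weights \cite{BDK}, and, in the plane, for doubling $\Delta\phi$ \cite{MMO}. In \cite{Se1}, Seip treated the radial weights lying between the Hardy and the standard Bergman cases, and $H^2$ appeared as a degenerate endpoint.

All these results rely on rotation invariance or on a weight with a positive and regular Laplacian. They say nothing about a general measure, for which the space may resemble a Hardy space in some parts of the disk and a Bergman space in others. We prove one theorem that covers this general situation, the Hardy spaces included.

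Let $1<p<\infty$, and let $\mu$ be a nonnegative Borel measure on $\ov\D$. By a \emph{module} we mean a Banach space $X$ of analytic functions on $\D$, without common zeros and with continuous point evaluations, such that $zX\subset X$ and
\[ \|f\|^p=\int_{\ov\D}|f|^p\,d\mu . \]
If $\mu$ charges the circle $\T$, it is understood that each $f$ comes with boundary values, defined $\mu$-a.e., and that the passage to boundary values is linear and commutes with multiplication by $z$. If these values always vanish, we say that $X$ has \emph{no boundary part}. A module is reflexive, and functions analytic across $\T$ act on it as multipliers.

Put $b_w(z)=(z-w)/(1-\ov wz)$. A \emph{Bergman space} is a module in which $f/b_w\in X$ whenever $f\in X$ and $f(w)=0$. We call it \emph{regular} if there is a constant $A$ such that
\begin{equation}\label{reg}
\|f\|\le A\|b_wf\|,\qquad f\in X,\ w\in\D .
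\end{equation}
This will be our only hypothesis. It holds for $H^p$ and for the spaces of \cite{Se1}. It holds for the space of all analytic functions in $L^p(W\,d\sigma)$, where $\sigma$ is area measure, whenever this space is nontrivial and $\log W$ is uniformly continuous in the hyperbolic metric. Indeed, the integral of $|f|^pW$ over a hyperbolic unit disk is then controlled by the integral over a surrounding ring. Regularity is also inherited by closed $z$-invariant subspaces of index one without common zeros, such as the closure of the polynomials.

Theorem~1 below describes the Carleson measures of a regular space. Theorem~2, our main result, describes its interpolating and sampling sequences. Theorem~3 shows that the regular spaces are exactly those whose interpolating sequences are separated, so that no larger class admits such a description. We do not treat $p\le1$.

Several ingredients are borrowed. For $p=2$ our spaces belong to the class studied by Aleman, Richter, and Sundberg \cite{ARS}, and the positivity of the measure $\tau$ below is Misra's curvature inequality \cite{Mi}. Densities over star-like regions go back to Korenblum \cite{Ko}. We also use Luecking's kernel \cite{Lu2}, an exponential damping modelled on that of Jones \cite{Jo}, Rubio de Francia's iteration \cite{RF}, and slowly varying cutoffs in the spirit of Sj\"ostrand \cite{Sj}. The formulas in Section~7 are variants of those in \cite{Se,Se1}.

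\section{Carleson measures for $X$}

We write $U\lesssim V$ if $U\le CV$ for a constant $C$, and $U\simeq V$ if also $V\lesssim U$. We set
\[ \varrho(z,w)=|b_w(z)|,\qquad s_w(z)=\frac{1-|w|^2}{1-\ov wz},\qquad dm=\frac{d\sigma}{(1-|z|^2)^2}, \]
and $D(w,r)=\{z:\varrho(z,w)<r\}$. For a module $X$, let
\[ K(z)=\sup_{\|f\|\le1}|f(z)|^p,\qquad \varphi(z)=\frac1p\log\big((1-|z|^2)K(z)\big), \]
and let $f_w$ be a function of norm one with $|f_w(w)|^p=K(w)$. When $p=2$, $K$ is the reproducing kernel on the diagonal and $f_w$ is the normalized kernel. We shall see that $\varphi$ is always subharmonic. Its Riesz measure
\[ \tau=\frac1{2\pi}\Delta\varphi \]
will be called the \emph{curvature measure} of $X$. It vanishes for $H^p$ and is a multiple of $m$ for the standard Bergman spaces.

For a dyadic arc $I\subset\T$ of normalized length $|I|$, let
\[ Q_I=\{re^{it}:e^{it}\in I,\ 1-|I|\le r<1\},\qquad T_I=\{z\in Q_I:|z|<1-|I|/2\}, \]
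and fix a point $z_I$ in $T_I$. A \emph{sawtooth} with base $I$ is a set
\[ S=Q_I\setminus\bigcup_JQ_J, \]
where $J$ runs through a finite partition of $I$ into dyadic arcs. For real measures on $\D$ we put $\alpha[S]=\int_S(1-|z|)\,d\alpha$. We write $\alpha\preceq\beta$ if there is a constant $C$ such that
\[ \alpha[S]\le\beta[S]+C|I|\qquad\text{for every sawtooth $S$ with base $I$,} \]
and $\alpha\approx\beta$ if $\alpha\preceq\beta\preceq\alpha$.

A nonnegative measure $\nu$ on $\D$ is a Carleson measure for $X$ if $\int|f|^pd\nu\lesssim\|f\|^p$ for $f$ in $X$.

\begin{theorem}
Let $X$ be a regular Bergman space and $\nu$ a nonnegative Borel measure on $\D$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\nu$ is a Carleson measure for $X$;
\item[(b)] $\sup_w\int|f_w|^p\,d\nu<\infty$;
\item[(c)] $K\nu\preceq C\tau$ for some constant $C$.
\end{enumerate}
\end{theorem}

For $H^p$, condition (c) is Carleson's box condition \cite{CaC}. Descriptions for B\'ekoll\'e--Bonami weights and for radial doubling weights are in \cite{Lu1} and \cite{Se1,PR}.

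To apply our results, it is enough to know $K$ up to a bounded factor; see Lemma~\ref{pot}. If $K(z)\simeq K(w)$ for $\varrho(z,w)\le1/2$, no differentiation is needed either, since then
\begin{equation}\label{explicit}
\tau[S]=\frac1p\sum_J|J|\log\frac{|J|K(z_J)}{|I|K(z_I)}+O(|I|).
\end{equation}
This formula is proved in Section~4, and Theorem~1 in Section~5.

\section{Interpolation and sampling in $X$}

A sequence $\Lambda$ of distinct points in $\D$ is \emph{interpolating} for $X$ if the problem $f(\lambda)=a_\lambda$ has a solution in $X$ whenever $\sum|a_\lambda|^p/K(\lambda)<\infty$. It is \emph{sampling} if
\[ \sum_{\lambda\in\Lambda}\frac{|f(\lambda)|^p}{K(\lambda)}\simeq\|f\|^p,\qquad f\in X. \]
It is \emph{uniformly minimal} if there are functions $h_\lambda$ of bounded norm that vanish on $\Lambda\setminus\{\lambda\}$ and satisfy $|h_\lambda(\lambda)|^p=K(\lambda)$. Interpolating sequences are uniformly minimal by the open mapping theorem. Finally, $\Lambda$ is \emph{separated} if $\inf_{\lambda\ne\lambda'}\varrho(\lambda,\lambda')>0$.

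With $\nu_\Lambda=\sum\delta_\lambda$, we define the densities
\[ D^+(\Lambda)=\inf\{\theta>0:\nu_\Lambda\preceq\theta\tau\},\qquad D^-(\Lambda)=\sup\{\theta\ge0:\theta\tau\preceq\nu_\Lambda\}. \]

\begin{theorem}
Let $X$ be a regular Bergman space.

{\rm(I)} A sequence $\Lambda$ is interpolating for $X$ if and only if it is separated and $D^+(\Lambda)<1$. This is also equivalent to $\Lambda$ being uniformly minimal.

{\rm(S)} A sequence $\Lambda$ is sampling for $X$ if and only if $X$ has no boundary part, $D^+(\Lambda)<\infty$, and $\Lambda$ contains a separated sequence $\Lambda'$ with $D^-(\Lambda')>1$.
\end{theorem}

The density condition in (I) says that, for some $\theta<1$ and all sawtooths,
\begin{equation}\label{main}
\sum_{\lambda\in S}(1-|\lambda|)\le\theta\,\tau[S]+C|I|.
\end{equation}
For $H^p$ only the second term on the right is present, and we have Carleson's theorem. For a standard Bergman space the first term produces the critical density. In that case, the statement about uniform minimality is due to Schuster and Seip \cite{ScS}.

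Here is a nonradial example in which everything is explicit. Let $r_n(t)\in[1/2,1)$ be $2\pi$-periodic functions with a common Lipschitz constant, such that $1-r_n\ge a(1-r_{n+1})$ for some $a>1$. Let $X$ consist of all analytic $f$ with
\[ \|f\|^p=\sum_{n\ge1}2^{-n}\int_0^{2\pi}|f(r_n(t)e^{it})|^p\,dt<\infty, \]
and let $n(z)$ be the number of $n$ with $r_n(\arg z)\le|z|$. Each $T_I$ meets a bounded number of the curves. Cauchy's formula on the curve with index $n(z)+2$, and the test function $s_z^N$ with $N$ large, give $K(z)\simeq2^{n(z)}/(1-|z|)$. Hence $\int_{D(w,r)}|f|^pd\mu\lesssim r\|f\|^p$ for small $r$, and $X$ is regular. By \eqref{explicit},
\[ \tau[S]=\frac{\log2}{p}\sum_J|J|\big(n(z_J)-n(z_I)\big)+O(|I|). \]
Constant $r_n$ and $p=2$ give the spaces of \cite{Se1}, and we recognize the critical value $(\log2)/2$ found there.

\begin{theorem}
A Bergman space is regular if and only if all its interpolating sequences are separated.
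\end{theorem}

\begin{proof}
If $X$ is regular, then
\begin{equation}\label{zero}
|f(z)|\le A\varrho(z,w)K(z)^{1/p}\|f\|\qquad\text{when }f(w)=0,
\end{equation}
so uniformly minimal sequences are separated.

Conversely, assume that all interpolating sequences are separated. We claim that for some $r>0$,
\begin{equation}\label{quarter}
|f(z)|\le\tfrac14K(z)^{1/p}\|f\|\qquad\text{when }f(w)=0\text{ and }\varrho(z,w)<r.
\end{equation}
Otherwise there are pairs $w_j,z_j$ with $\varrho(w_j,z_j)\to0$ and functions violating this inequality. By normal families, $|w_j|\to1$. Combining the $j$th function with $f_{w_j}$, we solve the two-point problems at $w_j,z_j$ with uniform bounds.

Pass to a subsequence so that all the points are distinct and both $(w_j)$ and $(z_j)$ are interpolating for $H^\infty$. By P.~Beurling's theorem \cite[Ch.~VII]{Ga}, such a sequence $(w_j)$ admits analytic functions $\beta_j$ with $\beta_j(w_k)=\delta_{jk}$ and $\sum|\beta_j|$ bounded. Let $h_j$ be the product of the $j$th functions for the two sequences. It vanishes at all other pairs, and its values at $w_j$ and $z_j$ tend to $1$. H\"older's inequality gives $\|\sum h_jF_j\|^p\lesssim\sum\|F_j\|^p$ for $F_j$ in $X$ (dilate the $h_j$ and take weak limits). Thus, after finitely many pairs are discarded, the union is interpolating. It is not separated, and this contradiction proves \eqref{quarter}.

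Any $f$ in $X$ differs from $(f(w)/f_w(w))f_w$ by a function of norm at most $2\|f\|$ that vanishes at $w$. So \eqref{quarter} gives $K^{1/p}\le|f_w|+K^{1/p}/2$ in $D(w,r)$, that is,
\begin{equation}\label{local}
|f_w|^p\le K\le2^p|f_w|^p\qquad\text{in }D(w,r).
\end{equation}
Hence $|f|\le(4/r)\|b_wf\|\,|f_w|$ on the boundary of $D(w,r/2)$, and also inside by the maximum principle. Outside this disk, $|f|\le(2/r)|b_wf|$. Integration gives \eqref{reg}.
\end{proof}

Note that, by \eqref{zero}, every regular space satisfies \eqref{local} with $r=1/(4A)$.

\section{Curvature and potentials}

Call a continuous function $v$ \emph{tame} if there are $r$ and $C$ such that on every disk $D(w,r)$ it differs by at most $C$ from a harmonic function. By \eqref{local}, $\varphi$ is tame when $X$ is regular. Call a measure $\alpha$ \emph{locally bounded} if $\sup_I|\alpha|(T_I)<\infty$, and put
\[ \alpha^*(z)=\frac1\pi\int(1-\varrho(z,\zeta)^2)^2\,d\alpha(\zeta). \]
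This function is then bounded. With Luecking's kernel $k(z,\zeta)=\frac12|z|^2|s_\zeta(z)|^2$, we have
\begin{equation}\label{lap}
\Delta_zk(z,\zeta)=-\tfrac12\Delta_z\big(1-\varrho(z,\zeta)^2\big)=\frac{2(1-\varrho(z,\zeta)^2)^2}{(1-|z|^2)^2}.
\end{equation}

Let $v$ be tame and subharmonic with Riesz measure $\alpha$. Jensen's formula bounds $\int\log^+\big(r/(2\varrho(w,\zeta))\big)d\alpha(\zeta)$ uniformly in $w$. So $\alpha$ is locally bounded, and
\[ v^*(z)=v(z)-\int\Big(\log\varrho(z,\zeta)+\tfrac12\big(1-\varrho(z,\zeta)^2\big)\Big)d\alpha(\zeta) \]
differs from $v$ by a bounded function. By \eqref{lap}, $v^*$ is smooth and has Riesz measure $\alpha^*dm$. In particular, $v$ is tame for every radius $r<1$. For analytic $f$, $q>0$, and $r_1<r_2<1$, we therefore have
\begin{equation}\label{submean}
\sup_{D(w,r_1)}|f|^qe^{-qv}\lesssim\int_{D(w,r_2)}|f|^qe^{-qv}\,dm .
\end{equation}
The notation $v^*$ extends by linearity to differences of such functions.

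We shall use the following property of a sawtooth $S$ with base $I$:
\begin{equation}\label{edge}
\sum|L|\lesssim|I|,\quad\text{summed over the $T_L$ within a fixed hyperbolic distance of $\partial S$.}
\end{equation}
It holds because the corresponding sum for a single box $Q_J$ is $O(|J|)$.

The first lemma says that curvature is at least as large as the mass that defines the norm. It requires no division property, and we shall apply it to several auxiliary modules. Here and below, $K\mu$ is restricted to $\D$.

\begin{lemma}\label{curv}
Let $Y$ be a module with exponent $p$ and measure $\mu$.

{\rm(a)} The function $\varphi_Y$ is continuous and subharmonic.

{\rm(b)} Let $v\ge\varphi_Y$ be tame and $M>0$. There are $r,c>0$ such that
\[ d\tau_Y(w)\ge c\Big(\int_{D(w,r)}\frac{e^{pv(z)}}{1-|z|}\,d\mu(z)\Big)dm(w)\qquad\text{on }\{\varphi_Y>v-M\}. \]

{\rm(c)} If $\varphi_Y$ is tame, then $K_Y\mu\preceq C\tau_Y$ for some $C$.
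\end{lemma}

\begin{proof}
Point evaluations depend analytically on the point, so $K_Y$ is continuous. Fix $w$, and let $\omega$ be the probability measure $|f_w|^p\mu$. For $a=b_w(z)$ with $|a|=t$, we test $K_Y(z)$ with $f_w(1-\ov ab_w)^{-2/p}$. Since $1-|z|^2=(1-t^2)(1-|w|^2)|1+\ov wa|^{-2}$, we get
\[ p\varphi_Y(z)\ge\log\frac{(1-|w|^2)|f_w(z)|^p}{|1+\ov wa|^2}-\log\int\frac{1-t^2}{|1-\ov ab_w|^2}\,d\omega . \]
Let $M_t$ denote the mean over $|a|=t$. The first term on the right is subharmonic in $a$ and equals $p\varphi_Y(w)$ at $a=0$. Jensen's inequality for the second term gives
\begin{equation}\label{gain}
p\big(M_t\varphi_Y(w)-\varphi_Y(w)\big)\ge-\log\int\frac{1-t^2}{1-t^2|b_w|^2}\,d\omega\ge t^2\int(1-|b_w|^2)|f_w|^p\,d\mu .
\end{equation}
This proves (a).

Suppose $\varphi_Y(w)>v(w)-M$, and write $v=\operatorname{Re}h+O(1)$ with $h$ analytic on a disk of fixed radius about $w$. Then $(1-|w|)^{1/p}f_we^{-h}$ is bounded on that disk and bounded away from $0$ at $w$. By Schwarz's lemma, $|f_w|^p\gtrsim e^{pv}/(1-|z|)$ on a smaller disk $D(w,r)$. Insert this in \eqref{gain}, and integrate against $t^{-2}\chi\,dm$, where $\chi\ge0$ is a test function supported in $\{\varphi_Y>v-M\}$. The operator $M_t$ is symmetric with respect to $m$, and $t^{-2}(M_t\chi-\chi)\to\frac14(1-|w|^2)^2\Delta\chi$ as $t\to0$. This gives (b).

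For (c), take $v=\varphi_Y$, integrate (b) against $1-|w|$ over the $r$-neighborhood of $S$, and use \eqref{edge}.
\end{proof}

The next lemma connects sawtooth inequalities with bounded potentials, without any loss in the density.

\begin{lemma}\label{pot}
{\rm(a)} Let $\eta$ be a locally bounded real measure. If $2\pi\eta\le\Delta u$ for a function $u$ with $\sup_I\int_{T_I}|u|\,dm<\infty$, then $\eta\preceq0$.

{\rm(b)} Let $v$ be a difference of tame subharmonic functions whose Riesz measure $\alpha$ satisfies $0\preceq\alpha$. Then there are analytic functions $g_w$, with $g_w(z)$ continuous in $(w,z)$, such that
\[ g_w(w)=1,\qquad|g_w(z)|\lesssim e^{v(z)-v(w)} . \]
\end{lemma}

\begin{proof}
(a) Average the indicator function of $S$ with a smooth M\"obius invariant kernel of small support. We obtain a test function $0\le\chi\le1$ that agrees with the indicator outside a hyperbolic neighborhood of $\partial S$ and satisfies $|\nabla^j\chi|\lesssim(1-|z|)^{-j}$ for $j=1,2$. By \eqref{edge},
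\[ \eta[S]=\frac12\int(1-|z|^2)\chi\,d\eta+O(|I|)\le\frac1{4\pi}\int u\,\Delta\big((1-|z|^2)\chi\big)d\sigma+O(|I|). \]
The last Laplacian is $O((1-|z|)^{-1})$ near $\partial S$, equals $-4$ on the rest of $S$, and vanishes elsewhere. By \eqref{edge} again, the integral is $O(|I|)$.

(b) Put $\eta=-\alpha$, and let $V_I$ be the supremum of $\eta[S]$ over all sawtooths with base $I$, the empty one included. Then $0\le V_I\lesssim|I|$. If $I'$ and $I''$ are the halves of $I$, then
\[ \gamma_I=V_I-\eta[T_I]-V_{I'}-V_{I''} \]
satisfies $0\le\gamma_I\lesssim|I|$. So $\gamma=\sum\gamma_I(1-|z_I|)^{-1}\delta_{z_I}$ is nonnegative and locally bounded. The measures
\[ \pi_I=(1-|\zeta|)(\eta+\gamma)|_{T_I}-V_I\delta_{z_I}+V_{I'}\delta_{z_{I'}}+V_{I''}\delta_{z_{I''}} \]
have total mass $0$ and variation $O(|I|)$, and
\[ (1-|\zeta|)(\eta+\gamma)=V_\T\delta_{z_\T}+\sum_I\pi_I . \]
Set $P(z,\zeta)=(1-\varrho(z,\zeta)^2)/(1-|\zeta|)$ and
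\[ u(z)=-\frac12\Big(V_\T P(z,z_\T)+\sum_I\int P(z,\zeta)\,d\pi_I(\zeta)\Big). \]
Since $|\nabla_\zeta P|\lesssim(1-|z|)|1-\ov\zeta z|^{-3}$, the $I$th term is $O\big(|I|^2(1-|z|)|1-\ov{z_I}z|^{-3}\big)$. Hence $u$ is bounded, by the standard estimate
\begin{equation}\label{three}
\int_\D\frac{d\sigma(\zeta)}{|1-\ov\zeta z|^3}\lesssim\frac1{1-|z|}.
\end{equation}
By \eqref{lap}, $u$ has Riesz measure $(\eta+\gamma)^*dm$, and
\[ h_w(z)=v^*(z)+u(z)-\int k(b_w(z),b_w(\zeta))\,d\gamma(\zeta) \]
is harmonic. The integral is nonnegative and vanishes at $z=w$. Thus $h_w\le v+C$ and $h_w(w)\ge v(w)-C$. Let $g_w$ be the analytic function with $\log|g_w|=h_w-h_w(w)$ and $g_w(w)=1$.
\end{proof}

By part (a), tame subharmonic functions with bounded difference have equivalent Riesz measures. In particular, $\tau\approx\tau^*dm$.

We can now verify \eqref{explicit}. Under the assumption made there, $\varphi^*$ has bounded oscillation on the sets $T_I$, and $\tau^*$ is bounded. Hence $(1-|z|)|\nabla\varphi^*|\lesssim1$. We may assume $I\neq\T$. Apply Green's formula on $S$ to $\varphi^*$ and $\log(1/|z|)$. The term with the normal derivative of $\varphi^*$ is $O(|I|)$, because $\partial S$ has length $O(|I|)$. The other boundary term vanishes on the radial sides. On the circular arcs it gives $2\pi\sum|J|(\varphi(z_J)-\varphi(z_I))+O(|I|)$. Replacing $\log(1/|z|)$ by $1-|z|$ and $\tau^*dm$ by $\tau$ costs $O(|I|)$.

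\section{Proof of Theorem 1}

From now on $X$ is regular. A nonnegative function is \emph{slowly varying} if its values at points with $\varrho(z,w)\le1/2$ are comparable. We first construct a function $\Phi$ that replaces the counting function $n(z)$ of the radial theory.

\begin{lemma}\label{height}
Let $\alpha\ge0$ satisfy $\alpha\preceq C\tau$. There are a bounded, slowly varying function $\kappa$, a smooth, tame, subharmonic function $\Phi\ge0$ with Riesz measure $\kappa^*dm$, and a number $0<t_0\le1$ with the following properties. First, $\kappa\,dm\preceq C'\tau$ for some $C'$, and
\begin{equation}\label{dom}
\tau^*+\kappa^*+(1-|z|)|\nabla\Phi|\lesssim\kappa,\qquad(\alpha+K\mu)(T_I)\lesssim\kappa(z_I).
\end{equation}
Second, for $0<t\le t_0$, the kernel
\[ H_t(z,\zeta)=|s_\zeta(z)|^3e^{t(\Phi(\zeta)-\Phi(z))} \]
satisfies $H_t(z,\zeta)\lesssim|s_\zeta(z)|^2$ and, with constants independent of $t$,
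\begin{align}
\int H_t(z,\zeta)\kappa(\zeta)\,dm(\zeta)&\lesssim1/t,\label{S1}\\
\int|s_\zeta(z)|^3e^{-t\Phi(\zeta)}\kappa(\zeta)\,dm(\zeta)&\lesssim1/t,\label{S2}\\
\int H_t(z,\zeta)(1-|z|)\kappa(z)\,dm(z)&\lesssim(1-|\zeta|)/t.\label{S3}
\end{align}
\end{lemma}

\begin{proof}
We identify a function $g$ with the measure $g\,dm$. For $\beta\ge0$, put
\[ \|\beta\|_\tau=\sup_S\frac{\beta[S]}{\tau[S]+|I|},\qquad R\beta(z)=\int\frac{(1-|\zeta|)^2(1-|z|)}{|1-\ov\zeta z|^3}\,d\beta(\zeta). \]
Taking $S=T_I$, we get $\beta(T_I)\lesssim\|\beta\|_\tau$. So $R\beta\lesssim\|\beta\|_\tau$ by \eqref{three}. Separating $\zeta\in S$ from $\zeta\notin S$ and using \eqref{three} again, we find that
\[ (R\beta)[S]\lesssim\beta[S]+\|\beta\|_\tau\int_S\int_{\D\setminus S}\frac{d\sigma(\zeta)\,d\sigma(z)}{|1-\ov\zeta z|^3}. \]
With a box $Q_J$ in place of $S$, the inner integral is at most a constant times the reciprocal of $\max(1-|z|,\operatorname{dist}(z,\D\setminus Q_J))$, so the double integral is $O(|J|)$. Summing over the boxes that define $S$, we obtain $\|R\beta\|_\tau\le B\|\beta\|_\tau$ for a constant $B$.

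By Lemma~\ref{curv}(c), $\|K\mu\|_\tau<\infty$. Define
\[ \kappa=\sum_{n\ge1}(2B)^{-n}R^n(\tau+\alpha+K\mu),\qquad\Phi(z)=\int k(z,\zeta)\kappa(\zeta)\,dm(\zeta). \]
Then $\kappa$ is bounded and slowly varying, $\|\kappa\|_\tau<\infty$, and $R\kappa\le2B\kappa$. We have $\beta^*\lesssim R\beta$, $\beta(T_I)\lesssim R\beta(z_I)$, and $(1-|z|)|\nabla\Phi|\lesssim R\kappa$. This gives \eqref{dom}, and $\Phi$ is Lipschitz in the hyperbolic metric. With $r=|z|$,
\[ \partial_rk(z,\zeta)=r(1-|\zeta|^2)^2\,\frac{\operatorname{Re}(1-\ov\zeta z)}{|1-\ov\zeta z|^4}\ge0 . \]
So $\Phi$ increases along radii. Integrating over $D(z,1/2)$ only, we see that
\begin{equation}\label{radial}
\kappa\lesssim(1-r)\,\partial_r\Phi,\qquad r\ge1/2 .
\end{equation}

Given $z$ and $\zeta$, let $z'$ and $\zeta'$ be the points on their radii at distance $\min(1,|1-\ov\zeta z|)$ from $\T$. These two points are a bounded hyperbolic distance apart, and $|z'|\le|z|$, $|\zeta'|\le|\zeta|$. Hence
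\[ -C\le\Phi(\zeta)-\Phi(z')\le C\log\frac4{|s_\zeta(z)|},\qquad\Phi(z')\le\Phi(z). \]
If $t_0$ is small, it follows that
\begin{equation}\label{compare}
|s_\zeta(z)|\,e^{\pm t\Phi(\zeta)}\lesssim e^{\pm t\Phi(z')},\qquad0<t\le t_0 .
\end{equation}
In particular, $H_t(z,\zeta)\lesssim|s_\zeta(z)|^2$.

We split each of the three integrals according to $2^{-n}<|1-\ov\zeta z|\le2^{1-n}$, $n\ge0$. Fix $z$, and let $z_n$ be the point on its radius with $1-|z_n|=2^{-n}$. On the $n$th piece, $|s_\zeta(z)|^2$ is dominated by the kernel of $R$ at $z_n$. By \eqref{compare} and \eqref{radial}, the integral of $|s_\zeta(z)|^3e^{\pm t\Phi(\zeta)}\kappa(\zeta)$ over this piece is at most a constant times
\[ e^{\pm t\Phi(z_n)}\kappa(z_n)\lesssim\int_{|z_{n+1}|}^{|z_{n+2}|}e^{\pm t\Phi}\,\partial_r\Phi\,dr . \]
Only $n$ with $2^{1-n}\ge1-|z|$ occur, and summation gives \eqref{S1} and \eqref{S2}.

Now fix $\zeta$. The $n$th piece is covered by radial segments whose arguments fill an interval of length $O(2^{-n})$. Each begins at a point $z''$ with $1-|z''|=\min(1,2^{1-n})$. On the piece, \eqref{compare} gives
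\[ H_t(z,\zeta)\lesssim4^n(1-|\zeta|)^2e^{-t(\Phi(z)-\Phi(z''))} . \]
By \eqref{radial}, the integral of the exponential against $\kappa\,dr/(1-r)$ along a segment is $O(1/t)$. Summing over $2^{1-n}\ge1-|\zeta|$ gives \eqref{S3}.
\end{proof}

Since $H_t$ is slowly varying in each variable, \eqref{S1} and \eqref{S3} remain true with $\alpha$ or $K\mu$ in place of $\kappa\,dm$.

Let $\Omega_n=\{2^{-n-3}<1-|z|<2^{-n}\}$ and
\[ N_n(f)=\int_{\Omega_n}\frac{|f|^p}K\,dm . \]
Choose smooth functions $0\le\chi_n\le1$ with $|\nabla\chi_n|\lesssim2^n$, equal to $1$ for $1-|z|\ge2^{-n-1}$ and to $0$ for $1-|z|\le2^{-n-2}$.

\begin{lemma}\label{schur}
In the setting of Lemma~\ref{height}, fix $0<c\le t_0$, and let $\beta$ be $\alpha$ or $\kappa\,dm$. If $a\ge0$ and $|u(z)|e^{-\varphi(z)}\le\int H_c(z,\zeta)a(\zeta)\,d\beta(\zeta)$, then
\[ \int_\D|u|^p\,d\mu+\sup_nN_n(u)+\sup_\D\frac{|u|^p}K\lesssim\int a^p(1-|\zeta|)\,d\beta . \]
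\end{lemma}

\begin{proof}
By H\"older's inequality and \eqref{S1},
\[ \frac{|u(z)|^p}{K(z)}\lesssim(1-|z|)\int H_c(z,\zeta)a(\zeta)^p\,d\beta(\zeta). \]
For the first term, integrate against $K\mu$ and use \eqref{S3}. For the other two, use $H_c\lesssim|s_\zeta|^2$. Both $(1-|z|)|s_\zeta(z)|^2$ and its integral over $\Omega_n$ against $dm(z)$ are $O(1-|\zeta|)$.
\end{proof}

Applying the definition of $K(w)$ to $fs_w^{3/p}$, we get
\begin{equation}\label{point}
\frac{|f(w)|^p}{K(w)}\le\int|s_w|^3|f|^p\,d\mu,\qquad f\in X.
\end{equation}
The integral of $|s_w(z)|^3$ over $\Omega_n$ against $dm(w)$ is bounded on $\ov\D$, and it tends to $0$ when $|z|<1$. Hence $N_n(f)\lesssim\|f\|^p$, and $N_n(f)\to0$ if $X$ has no boundary part. The following converse allows us to recognize members of $X$ by their size.

\begin{lemma}\label{member}
If $g$ is analytic in $\D$ and $M=\int_\D|g|^pd\mu+\liminf_nN_n(g)<\infty$, then $g\in X$ and $\|g\|^p\lesssim M$.
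\end{lemma}

\begin{proof}
Partition $\D$ into Borel sets $E_j\subset D(w_j,r)$, where $(w_j)$ is separated and $r\le1/(4A)$ is small. For $\zeta$ in $E_j$, let $e_\zeta$ be the multiple of $f_{w_j}s_{w_j}^2$ with $e_\zeta(\zeta)=1$. Dividing out finitely many zeros, we find $f$ in $X$ with no zeros on the support of $\chi_n$. By the division property,
\[ g_n(z)=\frac1\pi\int\frac{f(z)/f(\zeta)-e_\zeta(z)}{z-\zeta}\,g(\zeta)\,\db\chi_n(\zeta)\,d\sigma(\zeta) \]
is the integral of a bounded, piecewise continuous $X$-valued function, so $g_n\in X$. The Cauchy--Pompeiu formula for $\chi_ng/f$ gives $g_n=\chi_ng-u_n$ in $\D$, and $\mu$-a.e.\ on $\T$, where $u_n$ is the contribution of $e_\zeta$. By \eqref{local},
\[ |u_n|\lesssim\sum_ja_j|f_{w_j}||s_{w_j}|^2,\qquad a_j=\sup_{E_j}|g|K^{-1/p}, \]
the sum being over those $E_j$ that meet the support of $\db\chi_n$. For these $j$, we have $\sum a_j^p\lesssim N_n(g)$ by \eqref{submean}. Also, $\sum|s_{w_j}|^2$ is uniformly bounded on $\ov\D$ and tends to $0$ in $\D$ as $n\to\infty$. H\"older's inequality gives $\int|u_n|^pd\mu\lesssim N_n(g)$. Along a subsequence we thus have $\limsup\|g_n\|^p\lesssim M$ and $g_n\to g$ pointwise. The result follows by reflexivity.
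\end{proof}

We come to the main estimate. It is here that $p>1$ is essential.

\begin{lemma}\label{embed}
With $\kappa$ as in Lemma~\ref{height}, we have $\int|f|^pK^{-1}\kappa\,dm\lesssim\|f\|^p$ for $f$ in $X$.
\end{lemma}

\begin{proof}
For $0<\delta\le t_0$, the integral
\[ J_\delta=\int\frac{|f|^p}Ke^{-\delta\Phi}\kappa\,dm \]
is finite by \eqref{point} and \eqref{S2}; the latter extends to $|z|=1$ by Fatou's lemma. We shall bound $J_\delta$ independently of $\delta$.

Fix $0<c\le t_0$ so small that $c\kappa^*dm\preceq\tau$, and let $g_\zeta$ be the functions of Lemma~\ref{pot}(b) for $v=\varphi-c\Phi$. For $w\in\D$ and $0<\varepsilon\le t_0/p$, put
\[ F=fs_w^{3/p}e^{-\varepsilon\Phi},\qquad u(z)=\frac1\pi\int\frac{g_\zeta(z)s_\zeta(z)^2}{z-\zeta}\,\db F(\zeta)\,d\sigma(\zeta). \]
By \eqref{dom}, $|\db F|\lesssim\varepsilon|F|\kappa/(1-|\zeta|)$. Hence
\[ |u(z)|e^{-\varphi(z)}\lesssim\varepsilon\int\frac{H_c(z,\zeta)}{\varrho(z,\zeta)}|F|e^{-\varphi}\kappa\,dm(\zeta)\lesssim\varepsilon\int H_c(z,\zeta)|F|e^{-\varphi}\kappa\,dm(\zeta), \]
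where we removed the integrable singularity by means of \eqref{submean}. Since $J_{p\varepsilon}<\infty$, the integral converges locally uniformly, and $F-u$ is analytic. Lemmas~\ref{schur} and \ref{member} show that $F-u\in X$. Combining their estimates with $|(F-u)(w)|^p\le K(w)\|F-u\|^p$, we obtain
\[ \frac{|F(w)|^p}{K(w)}\lesssim\int_\D|F|^p\,d\mu+\liminf_nN_n(F)+\varepsilon^p\int\frac{|F|^p}K\kappa\,dm . \]
The constant is independent of $w$ and $\varepsilon$.

Let $\delta\le p\varepsilon/2$ and $t=p\varepsilon-\delta$. Multiply by $e^{t\Phi(w)}\kappa(w)$ and integrate against $dm(w)$. The left side becomes $J_\delta$. On the right, \eqref{S1} gives
\[ \int|F(z)|^pe^{t\Phi(w)}\kappa(w)\,dm(w)\lesssim\varepsilon^{-1}|f(z)|^pe^{-\delta\Phi(z)} . \]
By Fubini's theorem, Fatou's lemma, and the bound $N_n(f)\lesssim\|f\|^p$,
\[ J_\delta\le C\varepsilon^{-1}\|f\|^p+C\varepsilon^{p-1}J_\delta . \]
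Choose $\varepsilon$ with $C\varepsilon^{p-1}\le1/2$, and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~1]
Clearly (a) implies (b). Assume (b), and let $Y=X\cap L^p(\nu)$ have the norm of $L^p(\mu+\nu)$. This is a module with $K_Y\simeq K$. So $\varphi_Y$ is tame, and $\tau_Y\approx\tau$ by Lemma~\ref{pot}(a). Lemma~\ref{curv}(c) for $Y$ now gives (c).

If (c) holds, take $\alpha=K\nu$ in Lemma~\ref{height}. By \eqref{submean} and \eqref{dom}, we have $\int|f|^pd\nu\lesssim\int|f|^pK^{-1}\kappa\,dm$. Thus (a) follows from Lemma~\ref{embed}.
\end{proof}

\section{Proof of the necessity of the conditions of Theorem 2}

For a separated sequence $\Lambda$, let $G$ be an analytic function with simple zeros exactly at $\Lambda$. Take $r$ so small that the disks $D(\lambda,2r)$ are disjoint, and put
\[ \psi(z)=\log|G(z)|+\sum_\lambda\log^+\frac r{\varrho(z,\lambda)} . \]
This function is tame and subharmonic. Its Riesz measure $\nu'$ is carried by the circles $\varrho(z,\lambda)=r$, and $\nu'\approx\nu_\Lambda$ by Lemma~\ref{pot}(a). Moreover,
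\begin{equation}\label{G}
|G(z)|\simeq e^{\psi(z)}\varrho(z,\Lambda),\qquad|G'(\lambda)|\simeq\frac{e^{\psi(\lambda)}}{1-|\lambda|}.
\end{equation}
In both parts of the theorem, the strict inequality will come from Lemma~\ref{curv}, applied to a module attached to $\Lambda$.

\begin{proof}[Proof of the necessity in part {\rm(I)}]
Let $\Lambda$ be nonempty and uniformly minimal. It is separated by \eqref{zero}. By \eqref{local} and Schwarz's lemma, we may choose $r$ so small that $|h_\lambda|^p\gtrsim K$ on $D(\lambda,2r)$.

Let $\kappa$ be given by Lemma~\ref{height} with $\alpha=0$. By Lemma~\ref{embed}, the measure $\mu_1=\mu+K^{-1}\kappa\,dm$ defines an equivalent norm on $X$. Consider
\[ Y=\{f/G:f\in X,\ f|_\Lambda=0\},\qquad\|f/G\|_Y=\|f\|_{L^p(\mu_1)} . \]
We give $f/G$ the boundary values of $f$. Then $Y$ is a module whose measure in $\D$ is $|G|^p\mu_1$; it has no common zeros because zeros can be divided out.

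By \eqref{zero} and \eqref{G}, we have $\varphi_Y\le\varphi^*-\psi+C$. Thus the continuous function
\[ v=\varphi^*-\psi-\varphi_Y \]
is bounded below. Testing with $b_\lambda h_\lambda/G$, we find $M$ such that the open set $W=\{v<M\}$ contains all the disks $D(\lambda,2r)$. Lemma~\ref{curv}(b), with the majorant $\varphi^*-\psi+C$, shows that on $W$
\[ d\tau_Y(w)\gtrsim\Big(\int_{D(w,r')}\varrho(z,\Lambda)^p\kappa\,dm\Big)dm(w)\gtrsim\kappa(w)\,dm(w) \]
for some $r'>0$. By \eqref{dom}, there is $0<\varepsilon<1$ such that $\tau_Y\ge\varepsilon\tau^*dm$ on $W$.

Put $u=\min(v,M)$ and $q=(1-\varepsilon)\varphi^*-\psi$. We claim that $u-q$ is superharmonic. On $W$ it equals $\varepsilon\varphi^*-\varphi_Y$, which is superharmonic there. Near a point $z\notin W$, the function $\psi$ is harmonic, so $M-q$ is superharmonic. Since $u-q\le M-q$ with equality at $z$, the mean value inequality holds at $z$ as well. This proves the claim, and hence
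\[ 2\pi\big(\nu'-(1-\varepsilon)\tau^*dm\big)\le\Delta(-u). \]
As $u$ is bounded, Lemma~\ref{pot}(a) gives $\nu_\Lambda\preceq(1-\varepsilon)\tau$.
\end{proof}

\begin{proof}[Proof of the necessity in part {\rm(S)}]
Let $\Lambda$ be sampling. Then $D^+(\Lambda)<\infty$ by Theorem~1; in particular, $\nu_\Lambda$ is locally bounded. The sampling inequality gives $\|z^nf\|\to0$, so $X$ has no boundary part.

We first pass to a separated subsequence. If $\varrho(\lambda,\lambda')<\delta$ and $\delta$ is small, then Schwarz's lemma for $f/f_\lambda$, together with \eqref{local} and \eqref{submean}, gives
\[ \frac{|f(\lambda)|^p}{K(\lambda)}\lesssim\frac{|f(\lambda')|^p}{K(\lambda')}+\delta^p\int_{D(\lambda,1/2)}\frac{|f|^p}K\,dm . \]
By Lemma~\ref{embed} with $\alpha=\nu_\Lambda$, the sum over $\lambda$ of the last terms is $O(\delta^p\|f\|^p)$. Hence a maximal $\delta$-separated subset of $\Lambda$ is sampling when $\delta$ is small. We may therefore assume that $\Lambda$ is separated.

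Let $p'=p/(p-1)$, and let $Z$ be the space of sequences $x=(x_\lambda)$ such that
\[ \|x\|^{p'}=\sum|x_\lambda|^{p'}K(\lambda)^{p'/p}<\infty,\qquad\sum x_\lambda f(\lambda)=0\quad\text{for all }f\in X. \]
For $x\in Z$ and $f\in X$, put $C_f(z)=\sum x_\lambda f(\lambda)/(z-\lambda)$. If $f,g\in X$, then $x$ annihilates $(g(z)f-f(z)g)/(\,\cdot-z)$, so $gC_f=fC_g$. Thus
\[ y_x=GC_f/f \]
does not depend on $f\ne0$. It is analytic in $\D$, and $y_x(\lambda)=x_\lambda G'(\lambda)$. Multiplying $x_\lambda$ by $\lambda$ multiplies $y_x$ by $z$. We give the space $Y$ of all functions $y_x$ the norm $\|x\|$. This is the $L^{p'}$ norm for the measure
\[ \mu_Y=\sum K(\lambda)^{p'/p}|G'(\lambda)|^{-p'}\delta_\lambda . \]
We claim that
\begin{equation}\label{dual}
\sup_{\|x\|\le1}|y_x(w)|\simeq\frac{e^{\psi(w)}}{(1-|w|)K(w)^{1/p}} .
\end{equation}

For $w\notin\Lambda$, the upper bound follows by taking $f=f_w$, since H\"older's inequality gives $|C_f(w)|\lesssim\|x\|/((1-|w|)\varrho(w,\Lambda))$.

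For the lower bound, let $\lambda_0$ be a point of $\Lambda$ with $\varrho(w,\lambda_0)=\varrho(w,\Lambda)>0$. By \eqref{reg} and the sampling inequality, $\|f\|^p\lesssim\sum|b_{\lambda_0}(\lambda)f(\lambda)|^p/K(\lambda)$. The Hahn--Banach theorem then provides a sequence $a$ with $\|a\|\lesssim K(w)^{1/p}$ such that
\begin{equation}\label{rep}
f(w)=\sum_{\lambda\ne\lambda_0}a_\lambda b_{\lambda_0}(\lambda)f(\lambda),\qquad f\in X.
\end{equation}
Put $x_\lambda=a_\lambda b_w(\lambda)$ for $\lambda\neq\lambda_0$. If $f(\lambda_0)=0$, then \eqref{rep} applied to $b_wf/b_{\lambda_0}$ gives $\sum_{\lambda\ne\lambda_0}x_\lambda f(\lambda)=0$. This functional is therefore a multiple of evaluation at $\lambda_0$, and its norm is $O(\|a\|)$. So we may choose $x_{\lambda_0}$ in such a way that $x\in Z$ and $\|x\|\lesssim K(w)^{1/p}$. For $f=b_{\lambda_0}f_w$, formula \eqref{rep} applied to $f_w/(1-\ov wz)$ gives $C_f(w)=-f_w(w)/(1-|w|^2)$. Hence
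\[ |y_x(w)|=\frac{|G(w)|}{\varrho(w,\Lambda)(1-|w|^2)}\simeq\frac{e^{\psi(w)}}{1-|w|}. \]
This proves \eqref{dual} off $\Lambda$, and by continuity everywhere.

It follows that $Y$ is a module with exponent $p'$, that $\varphi_Y=\psi-\varphi+O(1)$, and that $K_Y\mu_Y\simeq\nu_\Lambda$. By Lemmas~\ref{curv}(c) and \ref{pot}(a), there is $0<\varepsilon<1$ such that
\[ \varepsilon\nu_\Lambda\preceq\tau_Y\approx\nu_\Lambda-\tau . \]
Thus $D^-(\Lambda)\ge1/(1-\varepsilon)>1$.
\end{proof}

\section{Proof of the sufficiency of the conditions of Theorem 2}

In both parts we may take $\Lambda$ to be separated with $D^+(\Lambda)<\infty$. Indeed, in part (S) the upper sampling inequality follows from Theorem~1, and the lower one need only be proved for $\Lambda'$. Let $G$, $\psi$, and $\nu'$ be as in Section~6. Let $\kappa$ and $\Phi$ be given by Lemma~\ref{height} with $\alpha=\nu_\Lambda$. By \eqref{G},
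\begin{equation}\label{G2}
\frac{|G(z)|}{|G'(\lambda)|\,|z-\lambda|}\lesssim e^{\psi(z)-\psi(\lambda)}|s_\lambda(z)| .
\end{equation}

\begin{proof}[Proof of the sufficiency in part {\rm(I)}]
Since $D^+(\Lambda)<1$ and $\kappa^*dm\preceq C\tau$, we can choose $0<c\le t_0$ with $\nu'+c\kappa^*dm\preceq\tau$. Let $g_\lambda$ be the functions of Lemma~\ref{pot}(b) for $v=\varphi-\psi-c\Phi$. Given admissible data $(a_\lambda)$, set
\[ f(z)=\sum_\lambda a_\lambda\frac{G(z)}{G'(\lambda)(z-\lambda)}\,g_\lambda(z)s_\lambda(z)^2 . \]
By \eqref{G2}, the term with index $\lambda$ is at most a constant times $|a_\lambda|e^{\varphi(z)-\varphi(\lambda)}H_c(z,\lambda)$. Lemma~\ref{schur}, applied to the tails, shows that the series converges locally uniformly. Thus $f$ is analytic and $f(\lambda)=a_\lambda$. Lemmas~\ref{schur} and \ref{member} give $f\in X$ and
\[ \|f\|^p\lesssim\sum_\lambda\frac{|a_\lambda|^p}{K(\lambda)} . \qedhere \]
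\end{proof}

\begin{proof}[Proof of the sufficiency in part {\rm(S)}]
Now we can choose $0<c\le t_0$ with $\tau+c\kappa^*dm\preceq\nu'$. Let $g_w$ be the functions of Lemma~\ref{pot}(b) for $v=\psi-\varphi-c\Phi$. Fix $f\in X$ and $w\notin\Lambda$, and integrate the meromorphic function
\[ \frac{f(z)g_w(z)s_w(z)^2}{G(z)(z-w)} \]
against $\db\chi_n\,d\sigma$. Since $\Phi\ge0$, we have $|g_w/G|\le C_we^{-\varphi}/\varrho(z,\Lambda)$. By \eqref{submean} and H\"older's inequality, the integral is $O(N_n(f)^{1/p})$. This tends to $0$ because $X$ has no boundary part. Summing the residues, we arrive at
\[ f(w)=\sum_\lambda f(\lambda)\frac{G(w)}{G'(\lambda)(w-\lambda)}\,g_w(\lambda)s_w(\lambda)^2 . \]
The series converges absolutely by the estimates that follow. From \eqref{G2} we get
\[ |f(w)|e^{-\varphi(w)}\lesssim\sum_\lambda\frac{1-|\lambda|}{1-|w|}\,H_c(\lambda,w)\,|f(\lambda)|e^{-\varphi(\lambda)} . \]
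The coefficients of $|f(\lambda)|e^{-\varphi(\lambda)}$ have bounded sum by \eqref{S3}. H\"older's inequality therefore yields
\[ \frac{|f(w)|^p}{K(w)}\lesssim\sum_\lambda H_c(\lambda,w)\frac{|f(\lambda)|^p}{K(\lambda)}, \]
and this extends to $w\in\Lambda$ by continuity. Integrating against $K\mu$ and using \eqref{S1}, we conclude that $\|f\|^p\lesssim\sum|f(\lambda)|^p/K(\lambda)$.
\end{proof}

\end{document}
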